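\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem*{GS}{Geometric setting (GS)}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\CX}{\mathcal X}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
\newcommand{\om}{\omega}
\newcommand{\vph}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\Xreg}{X_0^{\mathrm{reg}}}
\newcommand{\Xsing}{X_0^{\mathrm{sing}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}
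\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Jac}{Jac}

\title{Continuity of Chern--Ricci flat metrics through geometric transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chern--Ricci flat metrics on a smoothing of a hermitian
Calabi--Yau variety converge, in the Gromov--Hausdorff sense, to the singular
Chern--Ricci flat metric. This singular metric is unique, and its completion is
homeomorphic to the variety. Together with a parallel result for crepant
resolutions, this gives a non-K\"ahler version of the continuity predicted by
Candelas and de la Ossa, in all dimensions and for arbitrary canonical
singularities. The main tool is a Schwarz lemma which requires only a bound on
the first Chern--Ricci form.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X_0$ be a Calabi--Yau variety, that is, a compact connected normal complex
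space of dimension $n\ge2$ with canonical singularities and trivial canonical
sheaf. We do not assume that $X_0$ is K\"ahler. When the singularities are
isolated, Pan \cite{Pan} showed that Chern--Ricci flat potentials stay bounded
along a smoothing of $X_0$. The purpose of this article is to determine what
happens to the metrics themselves.

\smallskip

In the K\"ahler case the answer is well understood. Candelas and de la Ossa
\cite{CO} predicted that Yau's metrics \cite{Yau} vary continuously through a
conifold transition. For projective transitions, Ruan--Zhang \cite{RuZ} and
Rong--Zhang \cite{RoZ} proved convergence to the singular metric of
Eyssidieux--Guedj--Zeriahi \cite{EGZ}. Song \cite{Song} and Donaldson--Sun
\cite{DS} identified the limit space with the variety, and Hein--Sun \cite{HS}
described the metric near a node. More recent results include diameter bounds in
K\"ahler families \cite{GPSS,GT}, the strict positivity of K\"ahler--Einstein
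currents \cite{GGZ,CCH}, and the identification of their metric completions on
log terminal K\"ahler spaces \cite{GSS}.

\smallskip

However, the transitions of Clemens and Friedman \cite{Cle,Fri}, on which Reid's
picture of the moduli of Calabi--Yau threefolds \cite{Reid} rests, leave the
K\"ahler category. Chern--Ricci flat metrics exist at every stage of such a
transition, by Tosatti--Weinkove \cite{TW} on manifolds and by Guedj--Lu
\cite{GL} on varieties. Bounded solutions are smooth on the regular locus
\cite{BLZ}, but little is known about their geometry. Even their uniqueness is
not covered by the theorem of Ko{\l}odziej--Nguyen \cite{KN}, since the
reference form degenerates on a resolution.

\smallskip

The closest metric results we know are the following. Friedman--Picard--Suan
\cite{FPS} proved continuity through conifold transitions for the balanced
metrics of Fu--Li--Yau \cite{FLY}, which are built by gluing explicit models.
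Guyett--Mc Gowan \cite{GM} study conifold contractions in the Fujiki class. Sun
\cite{Sun1,Sun2} obtained diameter bounds and convergence for the Chern--Ricci
flow on minimal models of general type, on surfaces or when the initial metric
is K\"ahler near the null locus. The general difficulty is the torsion: it has
no a priori bound, and without one the Chern--Ricci form does not control the
Riemannian geometry.

\subsection*{Gromov--Hausdorff continuity}

We treat the two sides of a transition together.

\begin{GS}
Let $X_0$ be a Calabi--Yau variety. We are in one of two cases.
\begin{enumerate}
\item[(a)] \emph{Smoothing.} The space $\CX$ is normal, $K_\CX$ is trivial, and
$\pi:\CX\to\D$ is a proper surjective holomorphic map with connected reduced
fibres $X_t$, smooth for $t\neq0$. We fix any hermitian metric $\om$ on $\CX$
and a trivialization $\Omega$ of $K_{\CX/\D}$. We let $F_t:X_t\to\CX$ be the
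inclusion, $\om_t=\om|_{X_t}$ and $\Omega_t=\Omega|_{X_t}$.
\item[(b)] \emph{Crepant resolution.} Here $\CX=X_0$, with any hermitian metric
$\om=\om_0$ and a trivialization $\Omega_0$ of $K_{X_0}$. We fix a crepant
resolution $\mu:\widehat X\to X_0$ and a hermitian metric $\beta$ on
$\widehat X$ such that $\partial\beta$ is the pull-back of a smooth form on
$X_0$. For $0<t\le1$ we let $X_t=\widehat X$, $F_t=\mu$,
$\om_t=\mu^*\om+t\beta$ and $\Omega_t=\mu^*\Omega_0$.
\end{enumerate}
\end{GS}

The condition on $\beta$ holds if $\beta$ is K\"ahler, or if $\Xsing$ is finite
and $\beta$ is K\"ahler near the exceptional set. Such a $\beta$ exists on every
projective crepant resolution and on every small resolution of nodes.

Put $\nu_t=i^{n^2}\Omega_t\wedge\overline{\Omega_t}$. The Chern--Ricci flat
metric $g_t=\om_t+dd^c\vph_t$ is defined by
\begin{equation}\tag{MA$_t$}\label{MA}
(\om_t+dd^c\vph_t)^n=c_t\nu_t,\qquad \sup_{X_t}\vph_t=0,
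\end{equation}
where $\vph_t$ is a bounded $\om_t$-psh function and $c_t>0$. For $t\ne0$ the
solution is unique and smooth.

\begin{bigthm}\label{thmA}
In the setting (GS), the following hold.
\begin{enumerate}
\item[(i)] For $t=0$, equation \eqref{MA} has exactly one solution. It satisfies
$g_0\ge C^{-1}\om_0$ for some $C>0$, and $g_t\to g_0$ smoothly on compact
subsets of $\Xreg$ as $t\to0$.
\item[(ii)] As $t\to0$, $(X_t,g_t)$ converges in the measured Gromov--Hausdorff
sense to the metric completion $Z$ of $(\Xreg,g_0)$.
\item[(iii)] The identity of $\Xreg$ extends to a homeomorphism $Z\to X_0$.
\item[(iv)] Every tangent cone of $Z$ is a metric cone, which is Ricci-flat and
K\"ahler outside a closed set of measure zero. A tangent cone at $z$ is
Euclidean if and only if $z\in\Xreg$.
\end{enumerate}
\end{bigthm}

By the uniqueness in (i), the two sides of a transition have the same limit.

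\begin{bigcor}
Suppose that $X_0$ has a smoothing as in (a) and a crepant resolution as in (b),
with the same $\om_0$. Let $g_t$ and $\widehat g_s$ be the corresponding
Chern--Ricci flat metrics. Then
\[
(\widehat X,\widehat g_s)\ \xrightarrow[s\to0]{}\ (X_0,d_{g_0})\
\xleftarrow[t\to0]{}\ (X_t,g_t)
\]
in the Gromov--Hausdorff sense.
\end{bigcor}

This applies to the conifold transitions of Clemens and Friedman, including
those which end at connected sums of copies of $S^3\times S^3$. We do not treat
varieties which fit into neither case of (GS), and we do not prove that tangent
cones are unique.

\subsection*{Uniform geometric estimates}

Theorem~\ref{thmA} relies on the following bounds. We write $\Rc$ for the
Riemannian Ricci tensor and $P_s$ for the Riemannian heat semigroup.

\begin{bigthm}\label{thmC}
In the setting (GS), there is a constant $C$ such that for all small $t\neq0$:
\begin{enumerate}
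\item[(i)] $F_t^*\om\le Cg_t$ and $|\partial g_t|_{g_t}\le C$;
\item[(ii)] $\int_0^\tau P_s|\Rc(g_t)|\,ds\le C\sqrt\tau$ on $X_t$, for
$0<\tau\le1$;
\item[(iii)] $\diam(X_t,g_t)\le C$, and
$C^{-1}r^{2n}\le\Vol B(x,r)\le Cr^{2n}$ for $x\in X_t$ and $r\le1$;
\item[(iv)] $\|f\|_{L^{2n/(n-1)}}\le C\|df\|_{L^2}$ for every $f$ of mean zero
on $(X_t,g_t)$.
\end{enumerate}
\end{bigthm}

Statement (ii) is a Kato bound. It replaces a pointwise lower Ricci bound and
gives access to the theory of Carron--Mondello--Tewodrose \cite{CMT,CMT2}.

\subsection*{A Schwarz lemma for the first Chern--Ricci form}

For K\"ahler metrics, Theorem~\ref{thmC}(i) follows from the Chern--Lu
inequality \cite{Lu} for $\log\tr_gF^*\om$. For hermitian metrics that
inequality involves the \emph{second} Chern--Ricci form, whereas the
Monge--Amp\`ere equation controls the first one, $\Ric(g)=-dd^c\log g^n$.
Estimating their difference directly costs a term cubic in $\tr_gF^*\om$, and
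the potential can only absorb a linear one. We use a different function, for
which the higher order terms form a perfect square.

\begin{bigthm}\label{thmD}
Let $(\CX,\om)$ be a hermitian complex space, $\mathcal K\subset\CX$ a compact
set and $\eta$ a smooth $(2,1)$-form on $\CX$. There is a constant
$B=B(n,\mathcal K,\om,\eta)$ with the following property. Let $(M,g)$ be an
$n$-dimensional hermitian manifold and $F:M\to\CX$ a holomorphic map with image
in $\mathcal K$. Assume that
\[
\partial g=F^*\eta\quad\text{and}\quad\Ric(g)\ge-A(g+F^*\om)
\]
for some $A\ge0$. Then
\[
\Delta_g\log\frac{(g+F^*\om)^n}{g^n}\ \ge\ -(A+B)\tr_gF^*\om .
\]
If moreover $M$ is compact and $g=\theta+dd^c\vph$ with $\vph$ smooth and
$\theta\ge F^*\om$, then
\[
F^*\om\le(A+B+2)^n\,e^{(A+B+1)\osc\vph}\,g.
\]
\end{bigthm}

\subsection*{Structure of the article}
\begin{itemize}
\item Section~\ref{sec:prelim} collects the tools we borrow and the
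$L^\infty$-estimate.
\item Section~\ref{sec:schwarz} proves Theorem~\ref{thmD}.
\item Section~\ref{sec:geom} proves Theorem~\ref{thmC}.
\item Section~\ref{sec:conv} proves uniqueness and convergence.
\item Section~\ref{sec:cones} describes the tangent cones.
\item Section~\ref{sec:top} identifies the limit with $X_0$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Smooth forms and hermitian metrics on a complex space are, locally, restrictions
of such objects under embeddings into $\C^N$. We set
$d^c=\frac i2(\bar\partial-\partial)$. Constants $C$ may change from line to
line and never depend on $t$, which is always small.

\subsection{Hermitian metrics}

We identify $g=ig_{l\bar j}dz^l\wedge d\bar z^j$ with the Riemannian metric
$g(\cdot,J\cdot)$, whose volume form is $dV_g=g^n/n!$. Its Chern connection
$\nabla$ has
\[
\Gamma^p_{li}=g^{p\bar j}\partial_lg_{i\bar j},\qquad
T_{li\bar j}=\partial_lg_{i\bar j}-\partial_ig_{l\bar j},\qquad
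R_{l\bar mi\bar j}=-g_{p\bar j}\partial_{\bar m}\Gamma^p_{li}.
\]
The two Chern--Ricci forms are $\Ric_{l\bar m}=g^{i\bar j}R_{l\bar mi\bar j}$
and $S_{i\bar j}=g^{l\bar m}R_{l\bar mi\bar j}$. One has
\begin{equation}\label{bianchi}
R_{i\bar ml\bar j}-R_{l\bar mi\bar j}=\nabla_{\bar m}T_{li\bar j},\qquad
\overline{R_{l\bar mi\bar j}}=R_{m\bar lj\bar i}.
\end{equation}
The Levi-Civita connection $D$ differs from $\nabla$ by a universal linear
expression in $T$. Hence $|DJ|\le C_n|T|$, and the Laplace--Beltrami operator
$L$ and the Chern Laplacian $\Delta=\tr_gdd^c$ satisfy
\begin{equation}\label{drift}
|Lf-2\Delta f|\le C_n|T|\,|df|.
\end{equation}

\begin{lem}\label{lem:log}
Suppose that $|T|\le A$, and let $h\le-1$ be smooth with $\Delta h\ge-A$. For
every compactly supported Lipschitz function $\zeta$,
\[
\int\zeta^2|d\log(-h)|^2dV_g\le C(n,A)\int(\zeta^2+|d\zeta|^2)\,dV_g.
\]
\end{lem}

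\begin{proof}
For $\ell=\log(-h)$ we have $|d\ell|^2+L\ell=Lh/h\le C(1+|d\ell|)$, by
\eqref{drift}. Multiply by $\zeta^2$, integrate by parts and apply the
Cauchy--Schwarz inequality.
\end{proof}

\subsection{Comparison geometry}\label{subsec:comp}

Let $(M,\tilde g)$ be a closed Riemannian manifold of dimension $2n$ with a
measure $\mathfrak m=e^{-v}dV_{\tilde g}$, weighted Laplacian $\tilde L$ and
distance $\tilde d$. For $N>2n$ and $K\ge0$, the condition $CD(-K,N)$ means
\[
\Rc_N:=\Rc(\tilde g)+\operatorname{Hess}_{\tilde g}v-\frac{dv\otimes dv}{N-2n}
\ \ge\ -K\tilde g .
\]
It has the following standard consequences \cite{BQ,BGL,CC}.
\begin{enumerate}
\item[(W1)] $\tilde L\,\tilde d(x,\cdot)^2\le2N+K\tilde d(x,\cdot)^2$ in the
barrier sense, and
$\mathfrak m(B(x,R))\le e^{KR^2}(R/r)^N\mathfrak m(B(x,r))$ for $r\le R$.
\item[(W2)] The local Poincar\'e inequality and the Cheeger--Colding segment
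inequality hold. In particular, given $f\ge0$ and two balls, some minimizing
geodesic $\gamma$ from one ball to the other satisfies
$\int_\gamma f\le C\int_Mf\,d\mathfrak m$. Here $C$ depends only on $K$, $N$,
a bound for the diameter and a lower bound for the measures of the balls.
\item[(W3)] $\|d\,e^{s\tilde L}f\|_\infty\le C(K)s^{-1/2}\|f\|_\infty$ for
$0<s\le1$.
\end{enumerate}
We also use the following special case of \cite[Theorem A]{CMT}.

\begin{thm}\label{thm:CMT}
Let $Y$ be a pointed Gromov--Hausdorff limit of closed Riemannian manifolds of
dimension $2n$ which satisfy, for a fixed $C$, the bounds
$\int_0^\tau P_s|\Rc|\,ds\le C\sqrt\tau$ for $\tau\le1$ and
$\Vol B(x,1)\ge C^{-1}$. Then their volume measures converge to the Hausdorff
measure $\mathcal H^{2n}$. All tangent cones of $Y$ are metric cones, and at
almost every point the only tangent cone is $\R^{2n}$.
\end{thm}

\subsection{Uniform $L^\infty$-estimate}

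We need the estimates of \cite{Pan,GL} in the following form.

\begin{prop}\label{prop:Linfty}
In the setting (GS) there are $q>1$ and $C$ with the following property. If
$t\ne0$ and $f\ge1$ is smooth with $\|f-1\|_{L^q(\nu_t)}\le1$, then the smooth
solution of
\[
(\om_t+dd^c\psi)^n=cf\nu_t,\qquad\sup\psi=0,
\]
satisfies $c+c^{-1}+\|\psi\|_\infty\le C$. Moreover $\nu_t(X_t)\le C$, and for
each $\vep>0$ there is a neighbourhood $\mathcal U$ of $\Xsing$ in $\CX$ with
$\limsup_{t\to0}\nu_t(F_t^{-1}\mathcal U)\le\vep$.
\end{prop}

\begin{proof}
\emph{Case (a).} The densities $\nu_t/\om_t^n$ are bounded in $L^p(\om_t^n)$ for
some $p>1$, by \cite[Lemma 4.4]{DGG}; see \cite[Section 6.2]{Pan}. The last two
assertions follow from H\"older's inequality and the weak continuity of
$\om^n\wedge[X_t]$. Take $q=p+1$. By the Cauchy--Schwarz inequality, the
densities $f\nu_t/\om_t^n$ are bounded in $L^{(p+1)/2}(\om_t^n)$. They are also
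bounded below near a fixed regular point of $X_0$. Thus \cite[Theorem A]{Pan}
gives the estimate, provided that $\om_t$-psh functions with supremum $0$ are
uniformly bounded in $L^1(\om_t^n)$. This is checked in \cite{Pan} for isolated
singularities, so we include an argument.

It suffices to consider such functions $u_j$ on $X_{t_j}$, with $t_j\to0$. Near
a point of $X_0$, embed $\CX$ in $\C^N\times\D$. For a generic linear map
$\ell:\C^N\to\C^n$, the map $(\ell,\pi)$ makes a neighbourhood of the point a
finite branched cover of the product of a ball $B$ and a disc. Finitely many
such $\ell$ give $\om_t^n\le C\sum_\ell\ell^*dV_{\C^n}$ near the point. Choose a
smooth $\rho\le0$ with $dd^c\rho\ge\om$. The sum $s_j$ and the maximum $m_j$ of
$u_j+\rho$ over the fibres of $\ell|_{X_{t_j}}$ are nonpositive psh functions on
$B$. Let $B'\Subset B$ be a ball over whose closure $X_0$ is smooth and
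unramified.

The set $\Xreg$ is connected and $\pi$ is a submersion along it. So, after
extraction, either $u_j\to-\infty$ locally uniformly along $\Xreg$, or $u_j$ is
locally bounded in $L^1$ there. In the first case $m_j\to-\infty$ on $B'$, hence
locally uniformly on $B$. This holds near each point of $X_0$, which contradicts
$\sup u_j=0$. In the second case $s_j$ is bounded in $L^1(B')$, hence in
$L^1_{\rm loc}(B)$. Summing over $\ell$ gives the required bound.

\emph{Case (b).} Now $\nu_t$ is a fixed smooth volume form, so the last two
assertions are clear. Take $q=2$. The argument of \cite{GL}, as presented in
\cite[Section 2.2]{Pan}, has three inputs: a Skoda estimate, an upper bound for
$c$, and bounded subsolutions for densities in $L^{q'}$, $q'>1$. The first two
are uniform because $\om_t\le\om_1$. Indeed $\psi$ is $\om_1$-psh and
$(\om_1+dd^c\psi)^n\ge c\nu_t$. The third is uniform because the subsolutions
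of \cite[Section 3]{GL} for the semipositive big form $\mu^*\om$ are also
subsolutions for $\om_t\ge\mu^*\om$.
\end{proof}

\section{The Schwarz lemma}\label{sec:schwarz}

\subsection{Proof of Theorem~\ref{thmD}}

Cover $\mathcal K$ by finitely many embeddings into $\C^N$, $N\ge n$, to which
$\om$ and $\eta$ extend. The constants below depend only on $n$, $N$, the Chern
torsion and curvature of the extended $\om$, and the $C^1$-norm of the extended
$\eta$. Using the Chern connections of $g$ and $\om$, set
\[
u=\tr_gF^*\om,\qquad H^c_{li}=\nabla_lF^c_i,\qquad
\Phi=\log\frac{(g+F^*\om)^n}{g^n}.
\]
Note that $\nabla_{\bar l}F^c_i=0$. At a given point choose unitary frames in
which $F^c_i=\sqrt{\lambda_i}\,\delta^c_i$. Put $\lambda_c=0$ for $c>n$, and
$b_c=(1+\lambda_c)^{-1}$. From now on all sums are written explicitly.

\smallskip
\noindent{\bf Step 1: The Laplacian of $\Phi$.}
The metric $G=g+F^*\om$ is induced on $T_M$ by the holomorphic embedding
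$\xi\mapsto(\xi,dF\xi)$ into $T_M\oplus F^*T_{\C^N}$. The second fundamental
form of this subbundle, evaluated on $(e_l,e_i)$, is the normal component of
$(0,H_{li})$. Its squared norm is $\sum_cb_c|H^c_{li}|^2$. The frame
$\sqrt{b_i}\,e_i$ is $G$-unitary, so the Gauss equation gives
\[
\Ric(G)_{l\bar l}=\sum_ib_i\Big(R_{l\bar li\bar i}
-\sum_cb_c|H^c_{li}|^2+O(\lambda_l\lambda_i)\Big).
\]
Since $dd^c\Phi=\Ric(g)-\Ric(G)$, we get
\begin{equation}\label{LapPhi}
\Delta\Phi=\sum_i(1-b_i)\Ric(g)_{i\bar i}
+\sum_{i,l}b_i\big(E_{li}+O(\lambda_l\lambda_i)\big),
\end{equation}
where
$E_{li}=R_{i\bar il\bar l}-R_{l\bar li\bar i}+\sum_cb_c|H^c_{li}|^2$.

\smallskip
\noindent{\bf Step 2: Completing the square.}
Fix $l$ and $i$, and put $\tau_c=\eta_{li\bar c}\sqrt{\lambda_l\lambda_i}$. The
hypothesis $\partial g=F^*\eta$ reads
\begin{equation}\label{torsion}
T_{li\bar j}=\sum_{a,b,c}\eta_{ab\bar c}\,F^a_lF^b_i\,\overline{F^c_j}.
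\end{equation}
An antiholomorphic derivative falls only on $\eta$ and on $\overline{F^c_j}$.
Using \eqref{bianchi} twice, we obtain
\[
R_{i\bar il\bar l}-R_{l\bar li\bar i}
=\nabla_{\bar l}T_{li\bar i}+\overline{\nabla_{\bar i}T_{li\bar l}}
=\operatorname{Re}\sum_c\tau_c\,\overline{(H^c_{li}+H^c_{il})}
+O(\lambda_l\lambda_i).
\]
The antisymmetric part of $H$ is given by the torsions of $g$ and $\om$. Since
$T_{li\bar p}=\tau_p\sqrt{\lambda_p}$,
\[
H^c_{il}-H^c_{li}=\sum_pT_{li\bar p}F^c_p+O(\sqrt{\lambda_l\lambda_i})
=\lambda_c\tau_c+O(\sqrt{\lambda_l\lambda_i}).
\]
Therefore
\begin{align*}
E_{li}&=\sum_c\Big(\frac{|H^c_{li}|^2}{1+\lambda_c}
+2\operatorname{Re}\big(\tau_c\overline{H^c_{li}}\big)
+\lambda_c|\tau_c|^2\Big)+O(\lambda_l\lambda_i)\\
&=\sum_c\Big(\frac{|H^c_{li}+(1+\lambda_c)\tau_c|^2}{1+\lambda_c}
-|\tau_c|^2\Big)+O(\lambda_l\lambda_i)\ \ge\ -C\lambda_l\lambda_i .
\end{align*}

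\smallskip
\noindent{\bf Step 3: Conclusion.}
We have $b_i\lambda_i\le1$ and $(1-b_i)\Ric(g)_{i\bar i}\ge-A\lambda_i$. So
\eqref{LapPhi} yields $\Delta\Phi\ge-(A+B)u$.

For the last assertion put $A'=A+B+1$. Since $\Delta\vph\le n-u$, we have
$\Delta(\Phi-A'\vph)\ge u-A'n$. At a maximum point of $\Phi-A'\vph$ this gives
$u\le A'n$, and thus $\Phi\le n\log(1+A')$. Hence
$1+\lambda_i\le e^\Phi\le(1+A')^ne^{A'\osc\vph}$ everywhere. \qed

\subsection{Torsion and curvature in families}

In the setting (GS), $\Ric(g_t)=0$ and $\partial g_t=F_t^*\eta_t$, where the
forms $\eta_t$ are bounded in $C^1$. Proposition~\ref{prop:Linfty} with $f=1$
bounds $\vph_t$ and $c_t^{\pm1}$. So Theorem~\ref{thmD} gives $u\le C$, and
\eqref{torsion} gives $|T|\le C$. This proves Theorem~\ref{thmC}(i).

The next observation is that the Riemannian Ricci tensor is at most linear in
$H$, while the Laplacian of the bounded function $u$ is quadratic in $H$.

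\begin{lem}\label{lem:curv}
On $(X_t,g_t)$ one has
\[
|S|+|\Rc|\le C(1+|H|),\qquad|du|\le C|H|,\qquad
\min(\Delta u,Lu)\ge\tfrac12|H|^2-C.
\]
\end{lem}

\begin{proof}
By \eqref{torsion}, all first covariant derivatives of $T$ are bounded by
$C(1+|H|)$. So is the difference between the curvature tensors of $D$ and
$\nabla$. By \eqref{bianchi}, each of the four traces of $R_{l\bar mi\bar j}$
differs from $\Ric(g_t)=0$ by derivatives of $T$. This proves the first
inequality. The second follows from $u=|dF|^2\le C$. Finally, the Bochner formula
for the holomorphic section $dF$ gives
\[
\Delta u=|H|^2+\sum_i\lambda_iS_{i\bar i}+O(u^2)\ge|H|^2-C(1+|H|),
\]
and \eqref{drift} gives the bound for $Lu$.
\end{proof}

\section{Uniform geometric estimates}\label{sec:geom}

In this section $g=g_t$ with $t\ne0$. We complete the proof of
Theorem~\ref{thmC}.

\subsection{The Kato bound and a conformal change}

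For $\tau\le1$, Lemma~\ref{lem:curv} gives
\[
\int_0^\tau P_s|H|^2ds\le2(P_\tau u-u)+C\tau\le C.
\]
By the Cauchy--Schwarz inequality $\int_0^\tau P_s|H|\,ds\le C\sqrt\tau$, which
proves Theorem~\ref{thmC}(ii).

The idea of converting a Kato bound into a curvature-dimension condition by a
time change is due to \cite{CMT2}, building on \cite{Stu}. Here the conformal
factor is explicit.

\begin{prop}\label{prop:CD}
For each $\vep\in(0,1]$ there is a smooth function $f$ with $-\vep\le f\le0$
such that $\tilde g=e^{2f}g$ and $\mathfrak m=e^{2f}dV_g$ satisfy
$CD(-C/\vep,2n+\vep)$. The weighted Laplacian is $\tilde L=e^{-2f}L$.
\end{prop}

\begin{proof}
Here $v=(2n-2)f$. The formulas for a conformal change give
\[
\Rc_{2n+\vep}=\Rc(g)-(Lf)\,g-(2n-2)\Big(1+\frac{2n-2}{\vep}\Big)df\otimes df .
\]
Take $f=-a\vep u$. By Lemma~\ref{lem:curv} the right-hand side is at least
\[
\Big(-C(1+|H|)+a\vep\big(\tfrac12|H|^2-C\big)-Ca^2\vep|H|^2\Big)g .
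\]
For a small fixed $a>0$ this is at least $-(C'/\vep)\tilde g$, and $au\le1$.
\end{proof}

\subsection{Volume and diameter}

Let $\CV(x,r)$ be the volume of $B(x,r)$ divided by that of the ball of radius
$r$ in $\R^{2n}$. We claim that
\begin{equation}\label{mono}
\CV(x,R)\le e^{CR}\,\CV(x,r)\qquad\text{for }0<r\le R\le1.
\end{equation}
If $R\le2r$, this follows from (W1) and Proposition~\ref{prop:CD} with
$\vep=R$. The general case follows by multiplying over dyadic scales. Letting
$r\to0$ gives $\CV(x,R)\le e^{CR}$.

To bound $\CV(x,1)$ from below we use an auxiliary Monge--Amp\`ere equation, in
the spirit of \cite{GPT}. Put $v_x=\nu_t(B(x,1))$. Let $0\le\chi\le1$ be smooth,
supported in $B(x,1)$ and equal to $1$ on $B(x,1/2)$. Let $\psi$ be given by
Proposition~\ref{prop:Linfty} for the density $1+v_x^{-1/q}\chi$. Then
$|\psi-\vph_t|\le C$, and the arithmetic-geometric mean inequality gives
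\[
\Delta(\psi-\vph_t)\ge C^{-1}v_x^{-1/(nq)}-n\qquad\text{on }B(x,1/2).
\]
Take $\vep=1$ in Proposition~\ref{prop:CD}. For a large uniform constant $A$,
the function $\psi-\vph_t-A\tilde d(x,\cdot)^2$ attains its maximum in
$B(x,1/2)$. At that point (W1) and \eqref{drift} give
$\Delta(\psi-\vph_t)\le CA$. Hence $v_x\ge C^{-1}$, and so
$\CV(x,1)\ge C^{-1}$.

Together with \eqref{mono}, this proves the volume bounds in
Theorem~\ref{thmC}(iii). The total volume is bounded, so the number of disjoint
unit balls is bounded, and so is the diameter.

\subsection{Sobolev and gradient estimates}

Keep $\vep=1$. The metrics $g$ and $\tilde g$ are uniformly equivalent, as are
the measures $dV_g$ and $\mathfrak m$. The Poincar\'e inequality (W2) and the
volume bounds therefore imply Theorem~\ref{thmC}(iv), by \cite[Theorem 5.1]{HK}.

We shall also need the estimate
\begin{equation}\label{grad}
\|df\|_\infty\le C(\|f\|_\infty+\|\Delta f\|_\infty),\qquad f\in C^\infty(X_t).
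\end{equation}
To prove it, write
$f=e^{s\tilde L}f-\int_0^se^{\sigma\tilde L}\tilde Lf\,d\sigma$. Then (W3) and
\eqref{drift} give
\[
\|df\|_\infty\le Cs^{-1/2}\|f\|_\infty
+Cs^{1/2}(\|\Delta f\|_\infty+\|df\|_\infty),
\]
and it suffices to fix $s$ small.

\section{Uniqueness and convergence}\label{sec:conv}

\subsection{Sequential limits}

Fix a sequence $t_j\to0$; we pass to subsequences freely. Compact subsets of
$\Xreg$ are identified with subsets of $X_{t_j}$, by a smooth trivialization of
$\pi$ in case (a) and by $\mu$ in case (b). On these sets, \eqref{MA} and
Theorem~\ref{thmC}(i) make $g_t$ uniformly equivalent to $\om_t$. By the
Evans--Krylov estimate \cite{TWWY} and Schauder theory, $c_{t_j}\to c_0$ and
$\vph_{t_j}\to\vph_0$ in $C^\infty_{\rm loc}(\Xreg)$. Since $X_0$ is normal,
$\vph_0$ extends to a bounded $\om_0$-psh function. Up to an additive constant,
it solves \eqref{MA} for $t=0$. Theorem~\ref{thmC}(i) and Lemma~\ref{lem:curv}
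hold for $g_0=\om_0+dd^c\vph_0$ on $\Xreg$.

By Theorems~\ref{thmC} and \ref{thm:CMT}, $(X_{t_j},g_{t_j})$ converges to a
compact metric measure space $(Z,d,\mathcal H^{2n})$. The maps $F_{t_j}$ are
uniformly Lipschitz, so they converge to a Lipschitz map
\[
F:Z\longrightarrow X_0 .
\]
A small $g_0$-ball around $x\in\Xreg$ is a smooth limit of balls in $X_{t_j}$,
and these contain the preimage of a fixed neighbourhood of $x$. So $F$
identifies $F^{-1}(\Xreg)$ with $\Xreg$, locally isometrically, and we regard
$\Xreg$ as an open subset of $Z$. Its complement has measure zero by
Proposition~\ref{prop:Linfty}. Hence $\Xreg$ is dense in $Z$. The map $F$ is
onto, as its image is compact and dense.

\begin{lem}\label{lem:cutoff}
There are compactly supported Lipschitz functions $\chi_i:\Xreg\to[0,1]$,
eventually equal to $1$ on each compact set, with
$\int|d\chi_i|^2dV_{g_0}\to0$.
\end{lem}

\begin{proof}
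Cover $X_0$ by finitely many open subsets of $\CX$ on which $\Xsing$ is the
polar set of a function $h_a=\log\sum_l|f_{a,l}|^2\le-2$, with $f_{a,l}$
holomorphic. Let $(\zeta_a)$ be a subordinate partition of unity. On $X_{t_j}$,
apply Lemma~\ref{lem:log} to the pull-backs of $\zeta_a$ and of the psh function
$\log(e^{h_a}+\delta)$. Letting $j\to\infty$ and $\delta\to0$, we find that
$\zeta_a\,d\log(-h_a)$ lies in $L^2(\Xreg,g_0)$.

Fix a smooth $\kappa:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. Then $\chi_i=\sum_a\zeta_a\,\kappa(i^{-1}\log(-h_a))$ has the
required properties, because $\sum_ad\zeta_a=0$.
\end{proof}

\begin{prop}\label{prop:completion}
The space $Z$ is the metric completion of $(\Xreg,g_0)$.
\end{prop}

\begin{proof}
Clearly $d\le d_{g_0}$ on $\Xreg$. For the converse we use the segment
inequality, as is usual for Ricci limit spaces. Let $x,y\in\Xreg$, and let
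$\vep,\delta>0$ be small. Regard $\chi_i$ as a function on $X_{t_j}$, and apply
(W2) to $|d\chi_i|$ and the metric $\tilde g$ of Proposition~\ref{prop:CD}.
For some fixed large $i$ and all large $j$, we get a $\tilde g$-minimizing
geodesic from $B(x,\delta)$ to $B(y,\delta)$ along which $\chi_i$ varies by less
than $1$. It starts where $\chi_i=1$. So it stays in the support of $\chi_i$,
where the metrics converge smoothly. Therefore
$d_{g_0}(x,y)\le e^{\vep}(d(x,y)+2\delta)+2\delta$.
\end{proof}

\subsection{Analysis on the regular locus}

The Sobolev inequality of Theorem~\ref{thmC}(iv) holds on $(\Xreg,g_0)$ for
bounded functions $f$ with $df\in L^2$. To see this, apply it on $X_{t_j}$ to
$\chi_if$ minus its mean, and let $j\to\infty$ and then $i\to\infty$. In what
follows, integrals and essential suprema are taken over the regular locus.

\begin{lem}\label{lem:moser}
\begin{enumerate}
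\item[(i)] Let $z\in Z$ and $r\le1$. Let $Q\ge0$ be a bounded function in
$W^{1,2}_{\rm loc}(B(z,2r)\cap\Xreg)$ with $\Delta Q\ge-Ar^{-2}Q$ weakly. Then
$\sup_{B(z,r)}Q\le C(A)\,r^{-2n}\int_{B(z,2r)}Q$.
\item[(ii)] A bounded function $v\in W^{1,2}_{\rm loc}(\Xreg)$ with
$\Delta v\ge0$ weakly is constant.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{drift}, $LQ\ge-2Ar^{-2}Q-C|dQ|$. Test this inequality against
$\chi_i^2\zeta^2Q^{s-1}$, where $s\ge2$ and $\zeta$ is a cut-off function of
$d(z,\cdot)$. Since $Q$ is bounded, the terms containing $d\chi_i$ disappear as
$i\to\infty$. What remains is the usual Caccioppoli inequality, and Moser
iteration applies.

(ii) We may assume that $v'=\sup v-v$ takes values in $[0,1/2]$. For
$0<\delta<1/2$, the function $Q=-\log(v'+\delta)\ge0$ satisfies $\Delta Q\ge0$
and $LQ\ge\frac12|dQ|^2-C$. Testing against $\chi_i^2$ gives $\int|dQ|^2\le C$.
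If $v$ is not constant, then $Q$ is bounded independently of $\delta$ on a set
of positive measure. The Sobolev inequality then bounds $\int Q$, and (i) bounds
$\sup Q$, independently of $\delta$. This is absurd, since
$\sup Q=-\log\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}(i) and (ii)}

Let $(\psi,c)$ be any solution of \eqref{MA} for $t=0$. The domination principle
\cite[Section 2.2]{Pan} gives $c=c_0$. The mixed Monge--Amp\`ere inequality
\cite[Lemma 1.9]{Ngu} then gives $(\om_0+dd^c\psi)\wedge g_0^{n-1}\ge g_0^n$ on
$\Xreg$, that is, $\Delta_{g_0}(\psi-\vph_0)\ge0$. Bounded quasi-psh functions
belong to $W^{1,2}_{\rm loc}$, so $\psi-\vph_0$ is constant by
Lemma~\ref{lem:moser}(ii). This proves uniqueness. In particular $g_0$ does not
depend on the sequence $(t_j)$. By Proposition~\ref{prop:completion}, neither
does $Z$. So the whole family converges. \qed

\begin{lem}\label{lem:lip}
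The function $\vph_0$ is the limit of functions $\psi_j$ on $X_{t_j}$ with
$|\psi_j|+|d\psi_j|+|L\psi_j|\le C$. In particular it extends to a Lipschitz
function on $Z$.
\end{lem}

\begin{proof}
Solve $(\Delta-1)\psi_j=n-u-\vph_{t_j}$ on $X_{t_j}$. The bounds follow from the
maximum principle, \eqref{grad} and \eqref{drift}. Let $\psi$ be a limit. Since
$\Delta\vph_0=n-u$, the bounded function $v=\psi-\vph_0$ satisfies $\Delta v=v$
on $\Xreg$. Then $\Delta(v^2)\ge2v^2$. By Lemma~\ref{lem:moser}(ii), $v^2$ is
constant, and hence zero.
\end{proof}

\section{Tangent cones}\label{sec:cones}

\subsection{An $\vep$-regularity lemma}

Fix $p>2n$. We adapt Anderson's argument \cite{And}. See also \cite{Pet} for the
properties of the $W^{2,p}$ harmonic radius $r_h$.

\begin{lem}\label{lem:eps}
There is $\vep_0>0$ with the following property. If $t\neq0$, $x\in X_t$,
$r\le\vep_0$ and $\CV(x,r)\ge1-\vep_0$, then $r_h(x)\ge\vep_0r$.
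\end{lem}

\begin{proof}
Suppose that $(x_j,r_j)$ are counterexamples for constants $\vep_j\to0$. Choose
$y_j$ minimizing $r_h(y)/(\sqrt{\vep_j}\,r_j-d(x_j,y))$ on
$B(x_j,\sqrt{\vep_j}\,r_j)$. Put $s_j=r_h(y_j)\le\vep_jr_j$, and divide
distances by $s_j$. The new harmonic radius is $1$ at $y_j$, and it is at least
$1/2$ on balls around $y_j$ whose radii tend to infinity. By \eqref{mono},
$\CV(y_j,\cdot)\to1$ uniformly at all scales up to $r_j$.

Let $F^c$ be the components of $F_{t_j}$ in a local embedding. In the new
metric, the functions $(F^c-F^c(y_j))/s_j$ have bounded gradient. They are
holomorphic, so by \eqref{drift} they have bounded Laplacian. Hence they are
bounded in $W^{2,p}_{\rm loc}$. It follows that $s_j|H|$ is bounded in
$L^p_{\rm loc}$ of the new metric, where $|H|$ is the original norm. By
Lemma~\ref{lem:curv}, the new Ricci tensor has norm at most $Cs_j^2(1+|H|)$, and
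so it tends to $0$ in $L^p_{\rm loc}$.

The elliptic equation for the metric in harmonic coordinates now gives
\emph{strong} $W^{2,p}_{\rm loc}$ subconvergence to a complete Ricci-flat
manifold. Its volume ratios equal $1$, so it is $\R^{2n}$. The harmonic radius
is continuous under strong convergence, which contradicts its normalization at
$y_j$.
\end{proof}

\subsection{Regular sets}

Let $(Y,o)$ be a tangent cone of $Z$ at $z_0$. It is the limit of
$(Z,\sqrt k\,d,z_0)$ along a sequence of real numbers $k\to\infty$. By a
diagonal argument it is also a limit of rescalings of the $X_{t_j}$, and these
satisfy the hypotheses of Theorem~\ref{thm:CMT}. Hence $Z$ and $Y$, with the
measure $\mathcal H^{2n}$, satisfy \eqref{mono} and the volume bounds of
Theorem~\ref{thmC}. Let $\CR(Z)$ and $\CR(Y)$ be the sets where
$\lim_{r\to0}\CV(\cdot,r)=1$.

\begin{prop}\label{prop:reg}
\begin{enumerate}
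\item[(i)] The set $\CR(Z)\supset\Xreg$ is open and is a Riemannian manifold
with a $C^{1,\alpha}$ metric. The complex structure $J$ extends to it as a
locally Lipschitz tensor. The function $\vph_0$ and the pull-backs of smooth
functions on $X_0$ belong to $W^{2,p}_{\rm loc}(\CR(Z))$.
\item[(ii)] The space $Y$ is a metric cone. The set $\CR(Y)$ is open, has full
measure and is invariant under dilations. It carries a smooth Ricci-flat
K\"ahler structure $(g_Y,J_Y)$, and $g_Y=dd^c(r^2/2)$ away from $o$, where
$r=d(o,\cdot)$.
\item[(iii)] Along a subsequence, each compact subset of $\CR(Y)$ has a
neighbourhood with $C^2$ open embeddings $\iota_k$ into $\CR(Z)$, compatible
with the Gromov--Hausdorff convergence, such that $\iota_k^*(kg_0)\to g_Y$ and
$\iota_k^*J\to J_Y$ uniformly.
\end{enumerate}
\end{prop}

\begin{proof}
By volume convergence, Lemma~\ref{lem:eps} provides harmonic charts of uniform
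size around points converging to a point of $\CR(Z)$. After rescaling, the same
holds for $\CR(Y)$. So both sets are open, and the metrics converge there in
$C^{1,\alpha}$. The rest of (i) follows from $|DJ|\le C$, Lemma~\ref{lem:lip},
Theorem~\ref{thmC}(i) and elliptic estimates.

Theorem~\ref{thm:CMT} shows that $Y$ is a cone and that $\CR(Y)$ has full
measure. Dilations preserve the density of $\mathcal H^{2n}$. As in the proof of
Lemma~\ref{lem:eps}, the rescaled Ricci tensors tend to $0$ in $L^p_{\rm loc}$,
so $g_Y$ is smooth and Ricci-flat. For the metric $kg_0$ we have
$|DJ|\le Ck^{-1/2}$. Hence the complex structures subconverge uniformly to a
parallel one. Finally, on a Riemannian cone the Hessian of $r^2/2$ is the
metric.
\end{proof}

\section{Identification of the limit}\label{sec:top}

It remains to show that $F:Z\to X_0$ is injective. We follow the peak section
method of Donaldson--Sun \cite{DS}. As there is no polarization, we use weighted
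holomorphic functions on a Stein neighbourhood.

Fix $z_0\in Z$ and a tangent cone $Y$ at $z_0$, and put $x=F(z_0)$. In a local
embedding centred at $x$, let $\rho$ be the hermitian quadratic form for which
$\vartheta=dd^c\rho-\om$ vanishes at $x$. Put $w=\vph_0+\rho$, so that
$dd^cw=g_0+\vartheta$. Since $g_0\ge C^{-1}\om_0$, there is a Stein
neighbourhood $U$ of $x$ in $X_0$ with
\begin{equation}\label{w}
\tfrac12g_0\le dd^cw\le2g_0\quad\text{on }U\cap\Xreg .
\end{equation}
By Lemma~\ref{lem:lip}, $w$ extends to a locally Lipschitz function on
$F^{-1}(U)$. For $f\in\CO(U)$ and $k\ge1$, set
\[
|f|_k=|f\circ F|\,e^{-kw/2},\qquad\nabla f=\partial f-kf\partial w,\qquad
B_k(z,R)=B(z,R/\sqrt k).
\]
We write $|\nabla f|_k=|\nabla f|_{g_0}e^{-kw/2}$.

\subsection{Estimates for holomorphic functions}

\begin{lem}\label{lem:hol}
If $B_k(z,8)\subset F^{-1}(U)$, then
\[
\sup_{B_k(z,1)}\big(|f|_k^2+k^{-1}|\nabla f|_k^2\big)
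\le C\int_{B_k(z,4)}|f|_k^2\,dV_{kg_0}.
\]
\end{lem}

By Proposition~\ref{prop:completion}, this also bounds the local Lipschitz
constant of $|f|_k$ on $(Z,\sqrt k\,d)$.

\begin{proof}
We drop the subscript $k$ from norms. Put $\xi=\nabla f$ and
\[
Q=|f|^2+k^{-1}|\xi|^2,\qquad
G=|\xi|^2+k^{-1}\big(|\nabla\xi|^2+|\overline\nabla\xi|^2\big).
\]
The function $Q$ is bounded on $B_k(z,4)$, because $F$ and $w$ are Lipschitz.
The curvature $\Theta=k(g_0+\vartheta)$ of the weight satisfies $|\Theta|\le Ck$
and $|\nabla\Theta|\le Ck(1+|H|)$. We have
$\nabla_{\bar j}\xi_i=-\Theta_{i\bar j}f$. The Bochner formula and the bound on
$S$ in Lemma~\ref{lem:curv} give
\begin{align*}
\Delta|f|^2&\ge|\xi|^2-Ck|f|^2,\\
\Delta|\xi|^2&\ge|\nabla\xi|^2+|\overline\nabla\xi|^2
-C(k+|H|)|\xi|^2-Ck(1+|H|)|f||\xi| .
\end{align*}
Hence $\Delta Q\ge G-C(k+\sqrt k|H|)Q$. Also $|dQ|\le C\sqrt{QG}$. For a small
fixed $a>0$, Lemma~\ref{lem:curv} yields
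\[
e^{-au}\Delta(e^{au}Q)\ge G-C(k+\sqrt k|H|)Q
+a\big(\tfrac12|H|^2-C\big)Q-Ca|H|\sqrt{QG}\ \ge\ -C'kQ .
\]
By Lemma~\ref{lem:moser}(i),
$\sup_{B_k(z,1)}Q\le C\int_{B_k(z,2)}Q\,dV_{kg_0}$. To bound the integral of
$k^{-1}|\xi|^2$, test the inequality for $\Delta|f|^2$ against
$\chi_i^2\zeta^2$, with $\zeta$ a cut-off function supported in $B_k(z,4)$.
\end{proof}

\subsection{From the cone to the variety}

Let $V\subset\CR(Y)$ be a compact domain with Lipschitz boundary, and let $P$ be
smooth near $V$ with $dd^cP=g_Y$. Let $\gamma_1,\dots,\gamma_b$ be smooth closed
$1$-forms near $V$ whose classes form a basis of $H^1(V,2\pi\mathbb Z)$. For a
Lipschitz function $\sigma$ supported in the interior of $V$, put
\[
\mathcal E_{m,\delta}(\sigma)
=\big\|\bar\partial\sigma+\tfrac m2\sigma\bar\partial P\big\|_{L^2(mg_Y)}
+\delta\sum_l\|\sigma\gamma_l\|_{L^2(mg_Y)} .
\]

\begin{lem}\label{lem:transplant}
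Let $\delta>0$. Along a subsequence, there are an integer
$1\le m\le\lceil1/\delta\rceil^b$ and functions $s_k:V\to S^1$ with the
following property. For each $\sigma$ there are $f_k\in\CO(U)$ such that
\[
\limsup_k\big\|f_ke^{-mkw/2}-(s_k\sigma)\circ\iota_k^{-1}\big\|_{L^2(U,mkg_0)}
\le C_n\,\mathcal E_{m,\delta}(\sigma),
\]
where the second function is extended by zero. If $b=0$, any integer $m\ge1$ may
be used.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:reg}, the form $a_k=\iota_k^*(k\,d^cw)-d^cP$ is of
class $W^{1,p}$. Almost everywhere, $da_k=\iota_k^*(kg_0+k\vartheta)-g_Y$. This
tends to $0$ uniformly, since $|\vartheta|_{g_0}=O(k^{-1/2})$ on $\iota_k(V)$.
The $L^2$ de Rham complex of $V$ has closed range and computes $H^*(V,\R)$. So
\[
a_k=d\alpha_k+\sum_lx_{k,l}\gamma_l+a_k',\qquad
\alpha_k\in W^{1,2}(V),\quad x_{k,l}\in\R,\quad\|a_k'\|_{L^2}\to0.
\]
Dirichlet's approximation theorem gives $m\le\lceil1/\delta\rceil^b$ and
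integers $N_{k,l}$ with $|mx_{k,l}-N_{k,l}|\le\delta$. Along a subsequence, $m$
does not depend on $k$. There is a function $s_k:V\to S^1$ of class $W^{1,2}$
with $ds_k=is_k(m\,d\alpha_k+\sum_lN_{k,l}\gamma_l)$.

Put $\tilde f_k=e^{mkw/2}(s_k\sigma)\circ\iota_k^{-1}$. Then
$e^{-mkw/2}\bar\partial\tilde f_k$ corresponds under $\iota_k$ to the
$(0,1)$-part, for $\iota_k^*J$, of
\[
s_k\Big(d\sigma-i\sigma\Big(m\,d^cP+\sum_l(mx_{k,l}-N_{k,l})\gamma_l
+ma_k'\Big)\Big).
\]
So its norm in $L^2(mkg_0)$ is at most
$C_n\mathcal E_{m,\delta}(\sigma)+o(1)$.

Remove from $U$ the zero set of a holomorphic function which vanishes on
$\Xsing$ but on no open set. What remains is a Stein manifold, on which $dd^cw$
is a K\"ahler metric satisfying \eqref{w}. The measure $dV_{g_0}$ is a constant
multiple of $\nu_0$. We may therefore apply H\"ormander's estimate for
$(n,1)$-forms \cite{Dem} to $\bar\partial\tilde f_k\wedge\Omega_0$, with the
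weight $mkw$. It gives a holomorphic function $f_k$ with the stated bound. Being
square integrable, $f_k$ extends to $U\cap\Xreg$, and then to $U$ by normality.
\end{proof}

\subsection{The singular set of the cone}

We need to cut off $Y\setminus\CR(Y)$ with small energy. We place this set in
the zero locus of a limit of holomorphic Jacobians, an idea we take from
Liu--Sz\'ekelyhidi \cite{LS}.

\begin{prop}\label{prop:wronskian}
For each $y\in\CR(Y)$ there is a Lipschitz function $W:Y\to[0,1/2]$ such that
$y\in\{W>0\}\subset\CR(Y)$ and
\[
\int_{B(o,R)\cap\{W>0\}}|d\log(-\log W^2)|^2<\infty\qquad\text{for all }R.
\]
Moreover, if $z_k\in Z$ converges to $y$, then $z_k\in\Xreg$ for infinitely
many $k$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1: A Wronskian.}
Choose holomorphic coordinates $\zeta$ centred at $y$, and a potential
$P=|\zeta|^2/2+O(|\zeta|^3)$. Let $V$ be a small closed ball on which
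$P\ge|\zeta|^2/4$, and let $\chi$ be a cut-off function in $V$ equal to $1$ near
$y$. Put
\[
\sigma_0=\chi e^{-mP/2},\qquad\sigma_i=\sqrt m\,\zeta_i\sigma_0\quad(1\le i\le n).
\]
These functions are bounded in $L^2(mg_Y)$, and
$\mathcal E_{m,\delta}(\sigma_i)\to0$ as $m\to\infty$. Let $f_0,\dots,f_n$ be
given by Lemma~\ref{lem:transplant}; we omit their dependence on $k$.

For a unit vector $a\in\C^{n+1}$, consider the function
$|\sum a_if_i|_{mk}\circ\iota_k-|\sum a_i\sigma_i|$. It is small in $L^2(mg_Y)$
when $m$, and then $k$, is large. By Lemma~\ref{lem:hol} it is uniformly
Lipschitz for $mg_Y$. So it is uniformly small on $\{\sqrt m|\zeta|\le1\}$. Take
$a=(1,0,\dots,0)$, and then vectors $a$ for which $\sum a_i\sigma_i$ vanishes at
a given point. We find that $|f_0|_{mk}$ is bounded below on this ball, and that
$\Psi_k\circ\iota_k$ is uniformly close to $\sqrt m\,\zeta$, where
\[
\Psi_k=(f_1/f_0,\dots,f_n/f_0).
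\]
Fix a large $m$. The maps $\Psi_k\circ\iota_k$ are uniformly Lipschitz and
$\iota_k^*J\to J_Y$ uniformly. So they subconverge to a $J_Y$-holomorphic map
$\Psi$. By Cauchy's estimates, $\Jac\Psi(y)\ne0$.

Since $U$ is normal, the formula
\[
\sum_{i=0}^n(-1)^if_i\,df_0\wedge\dots\wedge\widehat{df_i}\wedge\dots\wedge df_n
=(mk)^{n/2}h_k\Omega_0
\]
defines $h_k\in\CO(U)$. Put $W_k=|h_k|_{(n+1)mk}$. The left-hand side does not
change if each $df_i$ is replaced by $\nabla f_i$, and $|\Omega_0|_{g_0}$ is
constant. So on any ball $B_k(z_0,R)$, for large $k$, Lemma~\ref{lem:hol} gives
\begin{equation}\label{wr}
W_k\le C\max_i|f_i|_{mk}\le C,\qquad
W_k=c\,|f_0|_{mk}^{n+1}\,|\Jac\Psi_k|_{mkg_0}\quad\text{where }f_0\neq0 .
\end{equation}
The constants $C,c>0$ do not depend on $k$ or $R$. By Lemma~\ref{lem:hol}
applied to $h_k$, the $W_k$ are uniformly Lipschitz. After multiplication by a
constant, they subconverge to a Lipschitz function $W:Y\to[0,1/2]$. Real
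Jacobian determinants of uniformly Lipschitz maps are weakly continuous under
uniform convergence. So \eqref{wr} gives $|\Jac\Psi|^2\le CW^2$ near $y$, and
$W(y)>0$.

\smallskip
\noindent{\bf Step 2: Points where $W>0$ are regular.}
Suppose that $W(y')>0$ and $z_k\to y'$. By \eqref{wr}, $W_k$ and one of the
$|f_i|_{mk}$ are bounded below on a ball $B_k(z_k,r_0)$, with $r_0$ independent
of $k$. After relabelling, assume that $i=0$.

Near each point of $F(B_k(z_k,r_0))$, the form
$d\Psi_k^1\wedge\dots\wedge d\Psi_k^n$ is a unit times $\Omega_0$. Replace
$d\Psi_k^i$ by $df$ in this product, and divide by the original product. By
normality, this defines a derivation $\delta_i$ of $\CO_{X_0}$, and
$\delta_i\Psi_k^j=\delta_{ij}$. A reduced space of dimension $n$ with $n$
holomorphic vector fields which are independent at a point is smooth at that
point \cite{Ros}. Hence $B_k(z_k,r_0)\subset\Xreg$. For $y'=y$, this proves the
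last assertion.

On this ball $d\Psi_k$ is bounded and its determinant is bounded below, for the
metric $mkg_0$. By lifting paths, $\Psi_k$ has an inverse branch on a Euclidean
ball of fixed radius around $\Psi_k(z_k)$. In these coordinates the metric
\[
mkg_0=-mk\vartheta+dd^c\big(-\log|f_0|^2_{mk}\big)
\]
is uniformly equivalent to the Euclidean one, and the displayed potential is
bounded. The ambient coordinates of $U$, multiplied by $\sqrt k$, are bounded
holomorphic functions. So $mk\vartheta$ is locally bounded in $C^\infty$. The
density of $(mkg_0)^n$ is the squared modulus of a holomorphic function, and it
is bounded above and below. By \cite{TWWY} and Schauder theory, the metrics
subconverge smoothly. Thus $y'\in\CR(Y)$.

\smallskip
\noindent{\bf Step 3: Energy.}
By \eqref{w}, $\Delta_{kg_0}\log(W_k^2+\vep)\ge-C$ for all $\vep>0$. Apply
Lemma~\ref{lem:log} for the metric $kg_0$, with test function the product of
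$\chi_i$ and a cut-off function of the distance to $z_0$. Let $i\to\infty$ and
$\vep\to0$. This bounds the energy of $\log(-\log W_k^2)$ on $B_k(z_0,R)$,
independently of $k$. The bound passes to compact subsets of $\{W>0\}$ by lower
semicontinuity.
\end{proof}

The manifold $\CR(Y)\setminus\{o\}$ is the Riemannian cone over a manifold
$\Sigma$ of finite volume.

\begin{lem}\label{lem:link}
For each $\vep>0$ there is a compactly supported Lipschitz function
$\chi:\Sigma\to[0,1]$ with $\int_\Sigma\big(|d\chi|^2+(1-\chi)^2\big)\le\vep$.
\end{lem}

\begin{proof}
Choose a compact subset $K\subset\CR(Y)$ of the annulus $\{1\le r\le2\}$, of
almost full measure. Cover $K$ by finitely many sets $\{W_l>0\}$ given by
Proposition~\ref{prop:wronskian}. With $\kappa$ as in Lemma~\ref{lem:cutoff},
consider the function $\max_l\kappa(A^{-1}\log(-\log W_l^2))$. Its support is a
closed subset of $Y$ contained in $\CR(Y)$. For large $A$ it equals $1$ on $K$,
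and its energy on the annulus is $O(A^{-2})$. By Fubini's theorem, its
restriction to a suitable level set of $r$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}(iii) and (iv)}

Suppose that $z_1\ne z_0$ and $F(z_1)=F(z_0)=x$. We show that $w(z_1)>w(z_0)$.

\smallskip
\noindent{\bf Step 1: A Gaussian on the cone.}
Let $\vep>0$, and take $\chi$ from Lemma~\ref{lem:link}. Choose a smooth
compactly supported function $\phi:(0,\infty)\to[0,1]$ with
\[
\int_0^\infty\big(\phi'^2+(1-\phi)^2\big)e^{-r^2/2}r^{2n-1}dr\le\vep .
\]
Put $P=r^2/2$ and $\sigma^{(m)}=\phi(\sqrt m\,r)\,\chi\,e^{-mr^2/4}$. Since
$n\ge2$, the $L^2(mg_Y)$-norms of $\sigma^{(m)}-e^{-mr^2/4}$ and of
$\bar\partial\sigma^{(m)}+\frac m2\sigma^{(m)}\bar\partial P$ are at most
$C\sqrt\vep$. Here and below $C$ is independent of $m$ and $\vep$.

Let $\Sigma'\subset\Sigma$ be a compact smooth domain whose interior contains
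the support of $\chi$. Choose closed forms $\gamma_1,\dots,\gamma_b$ giving a
basis of $H^1(\Sigma',2\pi\mathbb Z)$, and pull them back to the cone. They are
invariant under dilations, so $\|\sigma^{(m)}\gamma_l\|_{L^2(mg_Y)}$ does not
depend on $m$. We can thus fix $\delta$ so that
$\mathcal E_{m,\delta}(\sigma^{(m)})\le C\sqrt\vep$ for all $m$. Then we choose
$V=[r_1,r_2]\times\Sigma'$ so that its interior contains the support of
$\sigma^{(m)}$ for every $m\le\lceil1/\delta\rceil^b$.

\smallskip
\noindent{\bf Step 2: A peak function.}
Lemma~\ref{lem:transplant} provides such an $m$, and functions $f_k\in\CO(U)$
associated with $\sigma^{(m)}$. By Lemma~\ref{lem:hol}, $|f_k|_{mk}$ subconverges
to a $C$-Lipschitz function on $(Y,mg_Y)$. On the unit ball, its $L^2$-distance
to $e^{-mr^2/4}$ is at most $C\sqrt\vep$. By the lower bound on the volume of
balls, its value at $o$ exceeds $1/2$ if $\vep$ is small.

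For large $k$, the ball $B_{mk}(z_1,8)$ lies in $F^{-1}(U)$ and is disjoint from
$\iota_k(V)$. So Lemma~\ref{lem:hol} gives $|f_k|_{mk}(z_1)\le C\sqrt\vep$. For
$\vep$ small and $k$ large, we obtain
\[
|f_k(x)|\,e^{-mkw(z_1)/2}<\tfrac12<|f_k(x)|\,e^{-mkw(z_0)/2}.
\]
Therefore $w(z_1)>w(z_0)$.

\smallskip
\noindent{\bf Step 3: Conclusion.}
The function $w$ depends only on $x$. Exchanging the roles of $z_0$ and $z_1$
gives the opposite inequality, a contradiction. So $F:Z\to X_0$ is a continuous
bijection between compact Hausdorff spaces. This proves (iii).

The first assertion of (iv) is Proposition~\ref{prop:reg}(ii). If $Y$ is
Euclidean, apply Proposition~\ref{prop:wronskian} to $y=o$ and the constant
sequence $z_k=z_0$. It gives $z_0\in\Xreg$. The converse is clear. \qed

\end{document}
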